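\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\qf}{{\mathfrak q}}
\newcommand{\Wh}{\widehat{W}}
\newcommand{\vep}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
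\newcommand{\hgt}{\operatorname{ht}}

\title[Plancherel theorems for affine spherical functions]{Plancherel theorems for affine spherical functions and the spectrum of the Inozemtsev Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B67, 33C67, 43A90, 81R12, 82B23}
\keywords{Affine root systems, spherical functions, Inozemtsev Hamiltonian, KZB-heat equation, Plancherel theorem, Bethe ansatz, Gaudin determinant}

\begin{document}
\begin{abstract}
We develop the $L^2$-theory of the KZB-heat equation for affine root systems with repulsive coupling constants, including the Inozemtsev system with five couplings. At every nonzero imaginary level, the affine analog of Harish-Chandra's spherical transform is shown to be unitary. At the critical level we obtain eigenfunctions of the elliptic Hamiltonian itself. For small nome they form an orthogonal basis, they are labelled by the solutions of exact Bethe equations, and their squared norms are Gaudin determinants. For an arbitrary real nome the same formulas describe all of the spectrum except for a part of density zero.
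\end{abstract}

\maketitle

\section{Introduction}
Let $\wp$ be the Weierstrass function with periods $2\pi i$ and $2L$, where $L>0$, and set $(\omega_0,\dots,\omega_3)=(0,\pi i,L+\pi i,L)$. The Inozemtsev Hamiltonian \cite{Ino89}
\begin{multline}\label{eq:Ino}
-\sum_{j=1}^r\frac{\partial^2}{\partial y_j^2}+2l(l+1)\sum_{j<k}\big(\wp(y_j-y_k)+\wp(y_j+y_k)\big)\\
+\sum_{j=1}^r\sum_{m=0}^3 l_m(l_m+1)\wp(y_j+\omega_m)
\end{multline}
describes $r$ particles in the region $L>y_1>\dots>y_r>0$. For $r=1$ it is the Heun Hamiltonian studied in \cite{Tak03}, \cite{Rui09}. The spectral problem for \eqref{eq:Ino}, and for the elliptic Calogero-Moser operators of other root systems, has mainly been approached in two ways. For integer coupling constants there are Bloch eigenfunctions of Hermite type \cite{FV95}, \cite{CEO03}. For general coupling constants one can expand individual eigenfunctions around the trigonometric limit \cite{KT02}, \cite{Lan14}.

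For hyperbolic potentials there is a complete theory, modelled on harmonic analysis on symmetric spaces \cite{HC58}, \cite{HO87}, \cite{Opd95}. The eigenfunctions are sums of Harish-Chandra series over the Weyl group, the coefficients are given by the $c$-function, and a Plancherel theorem holds. Olshanetsky and Perelomov proposed that Kac-Moody algebras should lead to a similar theory for elliptic potentials \cite{OP83}. Etingof, Frenkel, and Kirillov found that spherical functions on affine groups satisfy the KZB-heat equation
\begin{align}\label{eq:heat-intro}
2\kappa\,\frac{\partial\Psi}{\partial L}=H_L\Psi ,
\end{align}
where $H_L$ is an elliptic Hamiltonian and $\kappa$ is the level shifted by the dual Coxeter number \cite{EK94}, \cite{EFK95}, \cite{EK95}. Kolb showed that twisted zonal spherical functions for $\widehat{\mathfrak{sl}}_2$ with the Chevalley involution satisfy \eqref{eq:heat-intro} for the Heun Hamiltonian \cite{Kol13}. This leaves two questions. Is there a Plancherel theorem for affine spherical functions? And do these functions solve the spectral problem for $H_L$?

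Here we answer both questions for repulsive couplings and for root systems of every type and rank. For \eqref{eq:Ino} the assumption is $l\ge0$, $l_0\ge l_1\ge 0$, and $l_3\ge l_2\ge0$. As in Heckman-Opdam theory, the couplings need not come from a symmetric pair. For imaginary $\kappa\neq0$ we sum the Harish-Chandra series of \eqref{eq:heat-intro} over the affine Weyl group, with coefficients given by the phase of a regularized $c$-function. Theorem \ref{thm:imag} states that the result is the kernel of a unitary operator, for every $L>0$.

Our main result concerns the critical level $\kappa=0$. There the weighted Harish-Chandra series of momentum $p$ has an essential singularity $e^{Y(p)/\kappa}$. The function $Y$ consists of an explicit part built from Gamma functions and a power series in the nome $q=e^{-L}$, whose coefficients are given by a recursion. For \eqref{eq:Ino} and large $L$ we prove that the Bethe equations
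\begin{align}\label{eq:Bethe-intro}
\frac{\partial Y}{\partial p_j}=\pi N_j,\qquad N_1>\dots>N_r>0,\quad N_j\in\Z,
\end{align}
have a unique real solution $p_N$ for each $N$. It determines an eigenfunction $\psi_N$ with eigenvalue $2\,\partial_LY(p_N)$. The $\psi_N$ form an orthogonal basis, and
\begin{align}\label{eq:Gaudin-intro}
\|\psi_N\|^2=2^r\det\Big(\frac{\partial^2Y}{\partial p_j\partial p_k}(p_N)\Big).
\end{align}
These formulas are exact, and the lower bound on $L$ does not depend on $N$. For arbitrary $L>0$ they hold outside a part of the spectrum of density zero, and the remaining eigenvalues follow by analytic continuation in $L$. The statement for all root systems is Theorem \ref{thm:crit}.

If the power series in $q$ is dropped, then \eqref{eq:Bethe-intro} becomes an asymptotic Bethe ansatz in the sense of Sutherland \cite{Sut04}. For the root system $A_r$, exact equations of this form were predicted from gauge theory by Nekrasov and Shatashvili \cite{NS09}, see Remark \ref{rem:NS}. They were tested numerically in \cite{HSZ18} and derived for two particles in \cite{BGG22}, and their analog for the Toda chain was derived in \cite{KT10}. Norm formulas of the shape \eqref{eq:Gaudin-intro} go back to Gaudin and Korepin \cite{Gau83}, \cite{Kor82}. They have been studied mainly for spin chains, lattice models, and point interactions, see \cite{Ems10} and the recent paper \cite{vD26}. To our knowledge, neither the unitarity theorem nor the norm formula for elliptic potentials in higher rank has appeared before.

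Several ingredients of the proofs are borrowed. The reduction to rank one along a wall follows the pattern of \cite{HO87}. For integer couplings of type $A$, sums over the affine Weyl group occur in \cite{EV02}. Eigenfunctions of elliptic operators were extracted from the limit $\kappa\to0$ in \cite{EK94}, \cite{FV95}, and our recursion at $\kappa=0$ is of the kind used in \cite{Lan14}. The idea that a conserved pairing and stationary phase produce a Hessian norm formula is due to Reshetikhin and Varchenko for the Gaudin model \cite{RV95}. Convexity was used to solve Bethe equations by Yang and Yang \cite{YY69}, and completeness was proved by deformation of the coupling constant in \cite{Dor93}, \cite{Ems10}. The main new step is to replace the hypergeometric integrals of \cite{RV95}, \cite{FV95}, which are not available for our couplings, by integrals of Harish-Chandra series over the spectral parameter. The affine Weyl group symmetry of these integrals enforces the boundary conditions on all walls of the alcove at once.

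Two restrictions should be noted. We do not treat attractive couplings, and this excludes the trivial characters in \cite{Kol13}. Moreover, for small $L$ we do not show that the Bethe roots of the exceptional states mentioned above continue as real solutions of \eqref{eq:Bethe-intro}.

The paper is organized as follows. Section \ref{sec:HC} introduces the Harish-Chandra series and gives estimates which are uniform in the momentum. Section \ref{sec:walls} defines the affine $c$-function and determines the behavior of the series at the walls. Imaginary levels are treated in Section \ref{sec:imag} and the critical level in Section \ref{sec:crit}. These two sections are independent of each other. An appendix collects the facts on Jacobi functions which we use.

\section{Harish-Chandra series for affine root systems}\label{sec:HC}
\subsection{The Hamiltonian}\label{sec:Ham}
Let $V$ be a Euclidean space of dimension $r$. We extend the inner product bilinearly to $V_\C$ and write $a^2=(a,a)$. Affine functions on $V$ are written as $\beta(x)=(\bar\beta,x)+\beta(0)$, and $\delta$ denotes the constant function $1$.

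Let $R\subset V$ be a reduced irreducible root system of rank $r$ with Weyl group $W$, positive roots $R^+$, and simple roots $\alpha_1,\dots,\alpha_r$. In the untwisted case let $\theta$ be the highest root and $d_\alpha=1$. In the twisted case let $\theta$ be the highest short root and $d_\alpha=|\alpha|^2/|\theta|^2$. The affine root system is
\[
\Phi=\{\alpha+m\delta\,|\,\alpha\in R,\ m\in d_\alpha\Z\}.
\]
For $\alpha\in\Phi$ the symbols $|\alpha|$, $\alpha^\vee$, $d_\alpha$ refer to $\bar\alpha$. Set $\alpha_0=\delta-\theta$, $Q^+=\sum_{j=0}^r\N_0\alpha_j$, and $\Phi^+=\Phi\cap Q^+$. We write $\hgt$ for the height on $Q^+$. The reflections $s_j$ in the hyperplanes $\alpha_j=0$ generate the affine Weyl group $\Wh=W\ltimes T$, where the lattice $T$ is spanned by the $d_\alpha\alpha^\vee$. Let $P$ be the dual lattice of $T$, and let $P^{++}$ be its set of regular dominant elements. Define
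\[
\ell(x)=\min_{0\le j\le r}\alpha_j(x),\qquad A=\{x\in V\,|\,\ell(x)>0\},\qquad \varrho(p)=\min_{\alpha\in R}|(p,\alpha)|.
\]
The $\Wh$-antiinvariant functions
\begin{align}\label{eq:hn}
h_n(x)=\sum_{w\in W}\sgn(w)e^{2\pi i(wn,x)},\qquad n\in P^{++},
\end{align}
are the Dirichlet eigenfunctions of the Laplacian $\Delta$ on the alcove $A$. They form an orthogonal basis of $L^2(A)$ with $\|h_n\|^2=|W|\vol(A)$.

The coupling constants are $\Wh$-invariant real functions $g,g'$ on $\Phi$. We assume throughout that
\begin{align}\label{eq:couplings}
g_\alpha\ge g'_\alpha\ge1,\qquad\text{and $g'_\alpha=1$ unless $(R,\alpha^\vee)\subset2\Z$.}
\end{align}
With $G_\alpha=g_\alpha(g_\alpha-1)$ and $G'_\alpha=g'_\alpha(g'_\alpha-1)$ set
\begin{align}\label{eq:u}
u_\alpha(s)=\frac{G_\alpha}{4\sinh^2(s/2)}-\frac{G'_\alpha}{4\cosh^2(s/2)}
=\frac{G_\alpha-G'_\alpha}{4\sinh^2(s/2)}+\frac{G'_\alpha}{\sinh^2 s}.
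\end{align}
The Hamiltonian is
\[
H_L=-L^{-2}\Delta+U,\qquad U(x,L)=\sum_{\alpha\in\Phi^+}|\alpha|^2u_\alpha(L\alpha(x)).
\]
One has $0\le U\le C\ell^{-2}$ on $A$. Hardy's inequality states that $\|f/\ell\|\le C\|\nabla f\|$ for $f\in H^1_0(A)$. Hence the form
\[
\qf_L(f,v)=\int_A\big((\nabla f,\nabla\bar v)+L^2Uf\bar v\big)\,dx
\]
is closed on $H^1_0(A)$. We consider $H_L$ as the self-adjoint operator associated with $L^{-2}\qf_L$. This is the Friedrichs extension, and it has compact resolvent. By \eqref{eq:couplings} and \eqref{eq:u} the function $s^2u_\alpha(s)$ is nonincreasing for $s>0$. Therefore
\begin{align}\label{eq:mono}
\partial_L\qf_L\le0.
\end{align}

\begin{eg}\label{eg:Ino}
Take $R=\{\pm e_j\}\cup\{\pm e_j\pm e_k\,|\,j<k\}$ in the twisted case. Then $T=2\Z^r$ and $A=\{1>x_1>\dots>x_r>0\}$. Let $g=l+1$ on the long roots, let $(g,g')=(l_0+1,l_1+1)$ on the orbit of $\alpha_r$, and let $(g,g')=(l_3+1,l_2+1)$ on the orbit of $\alpha_0$. In the coordinates $y=Lx$, the operator $H_L$ is \eqref{eq:Ino} up to an additive function of $L$. If $\Psi(x,L)$ solves \eqref{eq:heat-intro}, then $L^{-r/2}e^{\kappa y^2/2L}\Psi(y/L,L)$ solves the same equation with $\partial_L$ taken at fixed $y$. For $r=1$ and $L=-\pi i\tau$ this is, up to normalization, the Heun KZB-heat equation of \cite{Kol13}.
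\end{eg}

\subsection{Formal solutions}
Let $\cA$ be the algebra of formal series $f=\sum_{\beta\in Q^+}f_\beta e^{-\beta}$. The symbol $e^{-\beta}$ stands for the function $e^{-L\beta(x)}$, so that $q=e^{-\delta}$. We write $[f]_0=\sum_mf_{m\delta}q^m$. The expansion $u_\alpha(s)=\sum_{k\ge1}k(G_\alpha+(-1)^kG'_\alpha)e^{-ks}$ makes $U$ an element of $\cA$ with $[U]_0=0$.

For $a\in V_\C$ and $\kappa\neq0$ set
\[
e_{a,\kappa}=L^{r/2}\exp\Big(-\frac{L(a-\kappa x)^2}{2\kappa}\Big),\qquad D_\beta(a,\kappa)=\bar\beta^2-2(a,\bar\beta)-2\kappa\beta(0).
\]
Differentiation gives $(L^{-2}\Delta+2\kappa\partial_L)(e_{a,\kappa}e^{-\beta})=D_\beta\,e_{a,\kappa}e^{-\beta}$. Let $D$ act on $\cA$ by $De^{-\beta}=D_\beta e^{-\beta}$. The equation
\begin{align}\label{eq:X}
DX=UX,\qquad X_0=1,
\end{align}
has a unique solution $X(a,\kappa)$ whose coefficients are rational in $(a,\kappa)$. The \emph{Harish-Chandra series} $\Psi_{a,\kappa}=e_{a,\kappa}X(a,\kappa)$ is a formal solution of \eqref{eq:heat-intro}.

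The denominators $D_{m\delta}=-2\kappa m$ vanish at the critical level. To isolate them define
\[
Z=[X]_0,\qquad \varphi=X/Z,\qquad F=\kappa\log Z,\qquad \cE=2\partial_LF=-2q\partial_qF.
\]
Then \eqref{eq:X} becomes
\begin{align}\label{eq:phi}
D\varphi=(U-\cE)\varphi,\qquad [\varphi]_0=1,\qquad \cE=[U\varphi]_0.
\end{align}
This determines $\varphi$ and $\cE$ by induction on the height, and only the $D_\beta$ with $\bar\beta\ne0$ occur as denominators. Hence $\varphi$, $\cE$, and $F$ have Taylor expansions at $\kappa=0$. If $\bar\beta+\bar\gamma=0$, then $D_\beta(a,0)=D_\gamma(-a,0)$. Applying this to $[\varphi(-a,0)\,D\varphi(a,0)]_0$ gives $(\cE(a,0)-\cE(-a,0))[\varphi(a,0)\varphi(-a,0)]_0=0$, and so
\begin{align}\label{eq:even}
F(-a,0)=F(a,0).
\end{align}

\subsection{Estimates}
For $x\in A$ set $\|f\|_{x,L}=\sum_\beta|f_\beta|e^{-L\beta(x)}$. This norm is submultiplicative. We call $f\in\cA$ \emph{tame at $L$} if $\|f\|_{x,L}\le C\ell(x)^{-M}$ on $A$ for some $C,M$. We will often use the inequalities
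\begin{align}\label{eq:gain}
\beta(x)\ge\hgt(\beta)\ell(x)\ge\beta(0)\ell(x),\qquad\beta\in Q^+.
\end{align}
They show that a series which is tame at $L'$ remains tame at each $L>L'$ when its coefficients are multiplied by a polynomial in $\beta$. They also show that it tends to $f_0$ locally uniformly on $A$ as $L\to\infty$.

Fix $x_0\in A$ and define
\begin{gather*}
\eta=\tfrac14\min\{|\bar\beta|\,|\,\beta\in Q^+,\ \bar\beta\ne0\},\qquad
\mu=\mu(L)=\sum_{\alpha\in\Phi^+}\frac{g_\alpha^2|\alpha|^2}{2\sinh^2(L\alpha(x_0)/2)}.
\end{gather*}
Then $\|U\|_{x_0,L}\le\mu$, and $\mu$ decreases exponentially as $L\to\infty$. The following Harnack inequality reduces all estimates to the point $x_0$.

\begin{lem}\label{lem:Harnack}
Let $f,v\in\cA$ satisfy $f_0=1$, $\|v\|_{x,L}\le C_0\ell(x)^{-2}$ on $A$, and $|\bar\beta|^2|f_\beta|\le\sum_\gamma|v_\gamma||f_{\beta-\gamma}|$ for all $\beta$. Then $\|f\|_{x,L}\le C\ell(x)^{-M}\|f\|_{x_0,L}$, where $C$ and $M$ depend only on $C_0$ and $L$.
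\end{lem}
\begin{proof}
Let $S(x)=\sum_{\hgt\beta\le N}|f_\beta|e^{-L\beta(x)}$. The Cauchy-Schwarz inequality gives
\[
|\nabla S|^2\le L^2S\sum_{\hgt\beta\le N}|\bar\beta|^2|f_\beta|e^{-L\beta(x)}\le L^2C_0\ell^{-2}S^2.
\]
Integrate the resulting bound on $|\nabla\log S|$ along the segment from $x_0$ to $x$, using that $\ell$ is concave. Then let $N\to\infty$.
\end{proof}

\begin{prop}\label{prop:est-imag}
Let $\kappa\in i\R\setminus\{0\}$ and $L>0$. Then $X(a,\kappa)$ is tame at $L$, uniformly for $|\re a|<\eta$.
\end{prop}
\begin{proof}
One has $\re D_\beta\ge|\bar\beta|^2/2$ and $|D_{m\delta}|=2|\kappa|m$. Hence $|D_\beta|\ge c>0$ for all $\beta\ne0$. If $|D_\beta|\le2\mu$, then $|\bar\beta|^2\le4\mu$, and for given $\bar\beta$ the integer $\beta(0)$ lies in an interval of length $2\mu/|\kappa|$. So the number of such $\beta$ has a bound $N$ independent of $a$. Iteration of \eqref{eq:X} gives
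\[
X=\sum_{k\ge0}\ \sum_{0=\beta_0<\dots<\beta_k}e^{-\beta_k}\prod_{m=1}^k\frac{U_{\beta_m-\beta_{m-1}}}{D_{\beta_m}}.
\]
The elements of a chain are distinct. Therefore $\|X\|_{x_0,L}\le\max(1,2\mu/c)^N\sum_k2^{-k}$. Now apply Lemma \ref{lem:Harnack} with $v=2U$.
\end{proof}

At the critical level we need either a small nome or a momentum far from the walls. Both cases are covered by the quantity
\[
\zeta(p,L)=\frac{\mu(1+\mu)^3}{1+\varrho(p)}.
\]

\begin{prop}\label{prop:est-crit}
There are $\zeta_0,C>0$ such that the following holds on the open set
\[
\Omega=\{(a,L)\,|\,|\re a|<\eta,\ \zeta(\im a,L)<\zeta_0\}.
\]
Every Taylor coefficient of $\varphi$ and $F$ at $\kappa=0$ is tame at $L$, locally uniformly on $\Omega$, and so are its derivatives with respect to $a$. Moreover, $|\cE(a,0)|$ and $|F(a,0)|$ are at most $C\zeta(\im a,L)$.
\end{prop}
\begin{proof}
Fix $N\ge1$ and $|\kappa|\le2\eta^2/N$. We work modulo the ideal of terms with $\beta(0)>N$, in the Banach algebra defined by $\|\cdot\|_{x_0,L}$. For the remaining $\beta$ one has $\re D_\beta\ge|\bar\beta|^2/4$ if $\bar\beta\neq0$. Let $D^{-1}$ divide the coefficient of $e^{-\beta}$ by $D_\beta$ if $\bar\beta\ne0$, and replace it by zero otherwise. Set $Kf=D^{-1}(Uf)$ and $\varrho=\varrho(\im a)$.

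Every $\gamma$ with $U_\gamma\neq0$ is a positive multiple of a root, so $|\im(D_{\beta+\gamma}-D_\beta)|\ge2\varrho-4\eta^2$. Hence one of $|D_\beta|$, $|D_{\beta+\gamma}|$ is at least $\varrho-2\eta^2$. With a constant $C_1$ depending only on $\Phi$ we obtain
\[
\|D^{-1}\|\le C_1,\quad\|K\|\le C_1\mu,\quad\|K1\|\le\frac{C_1\mu}{1+\varrho},\quad\|K^2\|\le\frac{C_1\mu^2}{1+\varrho}.
\]
For small $\zeta$, the operator $(1-K)^{-1}=(1+K)(1-K^2)^{-1}$ thus has norm at most $2(1+C_1\mu)$. For $\tilde\varphi=\varphi-1$, Equation \eqref{eq:phi} is equivalent to
\[
\tilde\varphi=(1-K)^{-1}\big(K1-D^{-1}([U\tilde\varphi]_0\,\tilde\varphi)\big).
\]
On the ball of radius $4(1+C_1\mu)C_1\mu/(1+\varrho)$ the right hand side has Lipschitz constant $O(\zeta)$. For small $\zeta$ it is therefore a contraction of this ball. The fixed point is the formal solution, as the latter is unique. Hence the truncations of $\tilde\varphi$ and $\cE$ have norm at most $C\zeta$. The same then holds for $F=-\sum_m\cE_{m\delta}q^m/2m$. Taking $\kappa=0$ and $N\to\infty$ proves the last assertion.

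Given $(a,L)\in\Omega$, choose $L'<L$ with $(a,L')\in\Omega$. Lemma \ref{lem:Harnack}, applied to the truncations of $\varphi$ and $4(U-\cE)$, bounds the $\|\cdot\|_{x,L'}$-norm of the truncation of $\varphi$ by $C\ell(x)^{-M}$, uniformly in $N$ and $\kappa$. By Cauchy's estimate, the terms with $\beta(0)\le N$ in the $k$-th Taylor coefficient have norm at most $C_kN^k\ell(x)^{-M}$. By \eqref{eq:gain}, those with $\beta(0)=N$ gain a factor $e^{-(L-L')N\ell(x)}$ when $L'$ is replaced by $L$. Summation over $N$ proves tameness at $L$. The same argument applies to $F$, and derivatives in $a$ are controlled by Cauchy's estimate.
\end{proof}

\section{The affine $c$-function and the walls of the alcove}\label{sec:walls}
A single Harish-Chandra series is in general singular on the boundary of $A$. In this section we find the combinations which satisfy the boundary condition on a given wall. We also show that no further conditions arise at the corners.

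\subsection{Regular functions}
For $\vep>0$ let $\cT=\{x\in V_\C\,|\,\re x\in A,\ |\im x|<\vep\}$. Let $\cM$ be the Banach space of holomorphic functions on $\cT$ with finite norm $\sup\ell(\re x)^M|f(x)|$. Whenever $\cM$ is used, $L$ may be confined to a compact interval. We take $M$ sufficiently large and $\vep$ sufficiently small, in particular so that $L|\im\alpha_j(x)|<\pi$ on $\cT$. By \eqref{eq:gain}, a series which is tame at $L'$ defines a continuously differentiable function of $L>L'$ with values in $\cM$. Let $A_j$ denote the open facet of $A$ on which $\alpha_j$ vanishes, and write $g_j=g_{\alpha_j}$.

\begin{defi}
A function $f\in\cM$ is \emph{$j$-regular} if $\alpha_j^{-g_j}f$ extends to an $s_j$-invariant holomorphic function on $\{\re x\in A\cup A_j\cup s_jA,\ |\im x|<\vep\}$. It is \emph{regular} if it is $j$-regular for $j=0,\dots,r$.
\end{defi}

\begin{lem}\label{lem:reg}
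(1) The pointwise limit of a sequence of $j$-regular functions which is bounded in $\cM$ is $j$-regular. In particular, the $j$-regular functions form a closed subspace of $\cM$.

(2) Restriction to $A$ maps the space of regular functions continuously to $H^1_0(A)$.
\end{lem}
\begin{proof}
(1) Let $\re z\in A_j$ and $|\im z|<\vep$. Choose affine coordinates centered at $z$, the first of which is $t=\alpha_j(x)-\alpha_j(z)$. On a small polydisc, the extensions of the functions $\alpha_j^{-g_j}f$ are uniformly bounded by $C|\re t|^{-M'}$ for some $M'\in\N$. On a circle $|t|=\rho$ one has $|t^2+\rho^2|=2\rho|\re t|$. Multiply by $(t^2+\rho^2)^{M'}$ and apply the maximum principle in $t$. This shows that the extensions are uniformly bounded near $z$, and the claim follows from Montel's theorem.

(2) Let $f$ be regular and $z\in\partial A$. The stabilizer $W_z$ of $z$ is the finite group generated by the $s_j$ with $\alpha_j(z)=0$. Let $\pi_z=\prod\alpha^{g_\alpha}$, where $\alpha$ runs over the positive roots vanishing at $z$. As $s_j\in W_z$ permutes the factors other than $\alpha_j^{g_j}$, the function $f/\pi_z$ extends invariantly across each facet through $z$. By reflection we obtain a $W_z$-invariant holomorphic function on a neighborhood of $z$ in $V_\C$, outside the set $\Sigma$ of points whose real part lies on at least two mirrors.

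We remove the strata of $\Sigma$ in order of decreasing dimension. Near a point of a stratum, the remaining singular set lies in $\{\re t_1=\re t_2=0\}$ for suitable complex affine coordinates centered at this point. Our function is thus holomorphic where $\rho=\re t_1+(\re t_2)^2$ is positive. The Levi form of $\rho$ is positive in the complex tangential direction $t_2$. By E.~E.~Levi's extension theorem the function extends to a neighborhood of the point. The extension agrees with the given function because the complement of the singular set is locally connected.

Hence $f$ is the product of $\pi_z$ and a holomorphic function near $z$. As $g_\alpha\ge1$, it is Lipschitz on $\overline A$ and vanishes on $\partial A$. So $f\in H^1_0(A)$. Continuity follows from the closed graph theorem.
\end{proof}

\subsection{The phase of the $c$-function}
The group $\Wh$ acts on spectral parameters by $w\cdot a=\kappa\,w(a/\kappa)$. Thus $s_j\cdot a=s_ja$ for $j\neq0$, while $s_0\cdot a=s_\theta a+\kappa\theta^\vee$. For $\alpha\in\Phi$ set
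\[
\nu_\alpha=\nu_\alpha(a,\kappa)=\frac{2\big((a,\bar\alpha)+\kappa\alpha(0)\big)}{|\alpha|^2},\qquad\omega_\alpha=\frac{4d_\alpha\kappa}{|\alpha|^2}.
\]
Let $c_\alpha$, $\sigma_\alpha$, $\vartheta_\alpha$, $\Theta_\alpha$ be the functions of Appendix \ref{app} for the couplings $(g_\alpha,g'_\alpha)$. They satisfy $c_\alpha(\nu)/c_\alpha(-\nu)=-e^{\sigma_\alpha(\nu)}$. Harish-Chandra's $c$-function would be the divergent product $\prod_{\alpha\in\Phi^+}c_\alpha(\nu_\alpha)$. We only need its phase, which we regularize by solving the difference equation
\begin{align}\label{eq:S}
S_\alpha(z)-S_\alpha(z+\omega_\alpha)=\sigma_\alpha(z).
\end{align}
We drop the index $\alpha$ for the moment. For $\kappa\in i\R\setminus\{0\}$ we use the solution
\[
S(z)=-\frac z\omega\lim_{k\to\infty}\sigma(k\omega)+\sum_{k\ge0}\big(\sigma(z+k\omega)-\sigma(k\omega)\big).
\]
By \eqref{eq:sigma-est} it is holomorphic with bounded derivative for $|\re z|\le1/2$, and it maps $i\R$ to $i\R$. When we expand around $\kappa=0$ we use instead the formal Euler-Maclaurin solution
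\begin{align}\label{eq:EM}
S(z)=(1-e^{\omega\partial_z})^{-1}\sigma(z)=-\frac1\omega\int_0^z\sigma(t)\,dt+\frac{\sigma(z)}2-\frac{\omega\sigma'(z)}{12}+\cdots.
\end{align}

The set $\Phi^+$ is a disjoint union of progressions $\alpha+2d_\alpha\N_0\delta$, each of which lies in one $\Wh$-orbit. Their initial terms form the set
\[
\Phi^{\min}=\{\alpha,\ \alpha+d_\alpha\delta,\ -\alpha+d_\alpha\delta,\ -\alpha+2d_\alpha\delta\,|\,\alpha\in R^+\}.
\]
In both settings define
\[
B(a,\kappa)=\exp\Big(\frac12\sum_{\alpha\in\Phi^{\min}}S_\alpha(\nu_\alpha)\Big),\qquad\Xi(a,\kappa)=B(a,\kappa)\Psi_{a,\kappa}.
\]
The set $s_j\Phi^{\min}$ arises from $\Phi^{\min}$ by replacing $\alpha_j$ with $\alpha_j+2d_{\alpha_j}\delta$, and $-\alpha_j+2d_{\alpha_j}\delta$ with $-\alpha_j$. As $\sigma_\alpha$ is odd, Equation \eqref{eq:S} gives
\begin{align}\label{eq:exchange}
\frac{B(s_j\cdot a,\kappa)}{B(a,\kappa)}=e^{-\sigma_{\alpha_j}(\nu)}=-\frac{c_{\alpha_j}(-\nu)}{c_{\alpha_j}(\nu)},\qquad\nu=\nu_{\alpha_j}(a,\kappa).
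\end{align}
For imaginary $\kappa\ne0$ and $|\re a|<\eta$ one has $|\re\nu_\alpha|<1/2$. Hence $B$ is holomorphic and bounded on this tube, and $|B|=1$ on $iV$.

In the formal setting, inserting \eqref{eq:EM} and $X=e^{F/\kappa}\varphi$ gives
\begin{align}\label{eq:WKB}
\Xi(ip,\kappa)=e^{Y(p)/\kappa}\sum_{k\ge0}\kappa^k\,\Xi_k(p),
\end{align}
where
\begin{align}
Y(p)&=\frac{Lp^2}2-\sum_{\alpha\in R^+}\frac{|\alpha|^2}{4d_\alpha}\big(\Theta_\alpha+\Theta_{\alpha+d_\alpha\delta}\big)\big((p,\alpha^\vee)\big)+F(ip,0),\label{eq:Y}\\
\Xi_0(p)&=L^{r/2}\exp\Big(iL(p,x)-\frac i2\sum_{\alpha\in R^+}\vartheta_\alpha\big((p,\alpha^\vee)\big)+\partial_\kappa F(ip,0)\Big)\,\varphi(ip,0).\label{eq:Xi0}
\end{align}
We call $Y$ the \emph{Yang-Yang function}. By \eqref{eq:even} it is real for real $p$. By Proposition \ref{prop:est-crit}, for $(ip,L)\in\Omega$ each $\Xi_k(p)$ is an element of $\cM$ which is holomorphic in $p$ and continuously differentiable in $L$. The series \eqref{eq:WKB} satisfies \eqref{eq:heat-intro} order by order in $\kappa$.

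\subsection{Reduction to rank one}
Fix $j$ and write $\alpha=\alpha_j$, $s=L\alpha(x)$, $\nu=\nu_\alpha(a,\kappa)$, and $c=c_\alpha$. Let $J_\nu=J^+_\nu+J^+_{-\nu}$ be the Jacobi function of Appendix \ref{app} for the potential $u_\alpha$. Expanding the square in $e_{a,\kappa}$ gives
\[
e_{a,\kappa}=e^{\nu s/2}e^\perp,\qquad e_{s_j\cdot a,\kappa}=e^{-\nu s/2}e^\perp
\]
with an entire $s_j$-invariant function $e^\perp$ of $x$. For $\beta\in Q^+$ let $\beta^\perp=\beta-\frac12(\bar\beta,\alpha^\vee)\alpha$. These $s_j$-invariant affine functions form a monoid $Q^\perp$, which is freely generated by the $\alpha_m^\perp$ with $m\neq j$. It contains $\delta$.

\begin{lem}\label{lem:rank1}
There are rational functions $A_{\gamma,k}(a,\kappa)$, where $\gamma\in Q^\perp$ and $k\in\Z$, such that only finitely many are nonzero for each $\gamma$ and
\begin{equation}\label{eq:two}
\begin{aligned}
c(\nu)e^{\nu s/2}X(a,\kappa)&=\sum_{\gamma,k}A_{\gamma,k}\,e^{-\gamma}J^+_{\nu+k}(s),\\
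c(-\nu)e^{-\nu s/2}X(s_j\cdot a,\kappa)&=\sum_{\gamma,k}A_{\gamma,k}\,e^{-\gamma}J^+_{-\nu-k}(s).
\end{aligned}
\end{equation}
For fixed $\kappa\ne0$, their denominators do not vanish identically in $a$.
\end{lem}
\begin{proof}
Write $U=|\alpha|^2u_\alpha(s)+\sum_{\gamma\neq0}e^{-\gamma}U_\gamma(s)$. Root strings are finite, so $U_\gamma$ is a Laurent polynomial in $e^{s/2}$. It is even in $s$ because $s_j$ permutes $\Phi^+\setminus\{\alpha\}$. Hence it is a polynomial in $\cosh(s/2)$. If $g'_\alpha\neq1$, then by \eqref{eq:couplings} it is a polynomial in $\cosh s$.

Write the left hand side of either line of \eqref{eq:two} as $\sum_\gamma e^{-\gamma}f_\gamma(s)$. For $\gamma\in Q^\perp$ one has $D_\gamma(s_j\cdot a,\kappa)=D_\gamma(a,\kappa)$ and
\begin{align}\label{eq:Dk}
D_{\gamma-k\alpha/2}(a,\kappa)=D_\gamma(a,\kappa)+\tfrac14|\alpha|^2\big((\nu+k)^2-\nu^2\big).
\end{align}
Hence, for both lines, \eqref{eq:X} turns into the same system
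\begin{align}\label{eq:ODE}
\Big(|\alpha|^2\big(\partial_s^2-u_\alpha-\tfrac14\nu^2\big)+D_\gamma(a,\kappa)\Big)f_\gamma=\sum_{\gamma'\ne0}U_{\gamma'}f_{\gamma-\gamma'}.
\end{align}
One has $f_0=J^+_{\pm\nu}$, and we proceed by induction on $\gamma$. By \eqref{eq:recurrence}, the right hand side of \eqref{eq:ODE} is a finite linear combination of the $J^+_{\pm(\nu+k)}$, with the same rational coefficients for both signs. The operator on the left multiplies $J^+_{\pm(\nu+k)}$ by the scalar \eqref{eq:Dk}. For $\gamma\ne0$ and $\kappa\neq0$ this scalar does not vanish identically in $a$. Division by it gives a solution of the desired form. For generic $a$ this is the only solution of the form $\sum_{k\le k_0}c_ke^{(\pm\nu+k)s/2}$, because on such series the operator is triangular with diagonal entries of the form \eqref{eq:Dk}.
\end{proof}

\begin{prop}\label{prop:wall}
(1) For $\kappa\in i\R\setminus\{0\}$ and $|\re a|<\eta$, the function $\Xi(a,\kappa)-\Xi(s_j\cdot a,\kappa)$ is $j$-regular.

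(2) The function $Y$ is $W$-invariant. For $a=ip$ with $(a,L)\in\Omega$, the expression
\begin{align}\label{eq:diff}
e^{-Y(p)/\kappa}\big(\Xi(a,\kappa)-\Xi(s_j\cdot a,\kappa)\big)
\end{align}
is a power series in $\kappa$ with $j$-regular coefficients.
\end{prop}
\begin{proof}
By \eqref{eq:exchange} and Lemma \ref{lem:rank1} one has
\begin{align}\label{eq:sumJ}
\Xi(a,\kappa)-\Xi(s_j\cdot a,\kappa)=\frac{B(a,\kappa)e^\perp}{c(\nu)}\sum_{\gamma,k}A_{\gamma,k}\,e^{-\gamma}J_{\nu+k}(s).
\end{align}

(1) For generic $a$ each summand is $j$-regular. The partial sums over $\gamma$ are bounded in $\cM$ by Proposition \ref{prop:est-imag}, since they come from subseries of $X(a,\kappa)$ and $X(s_j\cdot a,\kappa)$. Lemma \ref{lem:reg}(1) gives the claim for generic $a$, and then for all $a$ by continuity.

(2) Divide both lines of \eqref{eq:two} by $Z(a,\kappa)$. As $\delta\in Q^\perp$, the right hand sides keep their form, with new rational coefficients $A'_{\gamma,k}$. Let $|\re a_0|<\eta$ and $\nu_\alpha(a_0,0)\notin\R$. The left hand side of the first line is now $c(\nu)e^{\nu s/2}\varphi(a,\kappa)$, and its coefficients are holomorphic at $(a_0,0)$. The coefficients of $J^+_{\nu+k}$ are holomorphic there too, and the leading one, $c(\nu+k)$, does not vanish. By descending induction on $k$, all $A'_{\gamma,k}$ are holomorphic at $(a_0,0)$.

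The second line now shows that $X(s_j\cdot a,\kappa)/Z(a,\kappa)$ has holomorphic coefficients at $(a_0,0)$. Apply $[\,\cdot\,]_0$ and take the logarithm. It follows that $(F(s_j\cdot a,\kappa)-F(a,\kappa))/\kappa$ has no pole at $\kappa=0$. Hence $F(a,0)$, and with it $Y$, is $W$-invariant. In particular \eqref{eq:diff} is a power series in $\kappa$.

By \eqref{eq:sumJ}, this series is the product of $\sum A'_{\gamma,k}e^{-\gamma}J_{\nu+k}(s)$ and $e^{-Y/\kappa}BZe^\perp/c(\nu)$. The second factor is a power series in $\kappa$ whose coefficients are entire $s_j$-invariant functions of $x$. Derivatives of $J_\nu$ with respect to $\nu$ are again $j$-regular. So at $a=a_0$ each partial sum over $\gamma$ has $j$-regular Taylor coefficients. In each order of $\kappa$, these are bounded in $\cM$ and converge pointwise by Proposition \ref{prop:est-crit}. We conclude as in (1).
\end{proof}

\section{The Plancherel theorem at imaginary level}\label{sec:imag}
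In this section $\kappa=i\hbar$ with $\hbar>0$. The case $\hbar<0$ follows by complex conjugation. We write $a=\kappa\xi$, so that $\Wh$ acts on $\xi$ in the same way as on $x$, and we set
\[
\Xi_\xi=\Big(\frac\kappa{2\pi}\Big)^{r/2}\Xi(\kappa\xi,\kappa)
=\Big(\frac{\kappa L}{2\pi}\Big)^{r/2}e^{-\kappa L(\xi-x)^2/2}B(\kappa\xi,\kappa)X(\kappa\xi,\kappa).
\]
The distribution $\sum_{w\in\Wh}\sgn(w)\Xi_{w\xi}(x)$ on $A\times A$ is the affine analog of a spherical function divided by the modulus of the $c$-function.

\begin{thm}\label{thm:imag}
Assume \eqref{eq:couplings}, and let $L>0$ be arbitrary. For $f\in C_c^\infty(A)$ the series
\[
(\cF_Lf)(\xi)=\sum_{w\in\Wh}\sgn(w)\int_Af(x)\,\overline{\Xi_{w\xi}(x,L)}\,dx
\]
converges absolutely and uniformly for $\xi\in A$. The map $\cF_L$ extends to a unitary operator on $L^2(A)$. For each $n\in P^{++}$, the function $\cF_L^{-1}h_n$ is a regular solution of the KZB-heat equation \eqref{eq:heat-intro} for $0<L<\infty$.
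\end{thm}

For $U=0$ this reduces to the classical solution for a particle in a uniformly expanding box \cite{DR69}. In general we first construct the functions $\cF_L^{-1}h_n$ directly.

\subsection{Wave packets}
Fix $0<\eta'<\eta/\hbar$. For $\xi_0\in V$ let $\cC(\xi_0)$ be the contour parametrized by $\xi=\xi_0+t-i\eta't/\sqrt{1+t^2}$ for $t\in V$. Define
\begin{align}\label{eq:kn}
k_n(x,L)=\int_{\cC(\xi_0)}h_n(\xi)\,\Xi_\xi(x,L)\,d\xi .
\end{align}

\begin{lem}\label{lem:kn}
The function $k_n$ is independent of $\xi_0$. It is regular, it is continuously differentiable in $L$ with values in $H^1_0(A)$, and it solves \eqref{eq:heat-intro}. As $L\to\infty$, it tends to $B(\kappa x,\kappa)h_n(x)$ locally uniformly on $A$.
\end{lem}
\begin{proof}
Take $\vep\le\eta'/2$. For $x\in\cT$ and $\xi\in\cC(\xi_0)$ one has
\[
\big|e^{-\kappa L(\xi-x)^2/2}\big|=e^{\hbar L(\re(\xi-x),\,\im(\xi-x))}\le Ce^{-\hbar L\eta'|t|/2},
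\]
locally uniformly in $\xi_0$ and $L$. The functions $h_n$ and $B$ are bounded on the contour, and $X$ is bounded in $\cM$ by Proposition \ref{prop:est-imag}. Hence \eqref{eq:kn} converges in $\cM$ and may be differentiated under the integral sign. It is independent of $\xi_0$ by Stokes' theorem.

Choose $\xi_0$ with $\alpha_j(\xi_0)=0$. Then $s_j$ preserves the contour, and $h_n(s_j\xi)=-h_n(\xi)$ gives
\[
k_n=\frac12\int_{\cC(\xi_0)}h_n(\xi)\big(\Xi_\xi-\Xi_{s_j\xi}\big)\,d\xi.
\]
So $k_n$ is regular by Proposition \ref{prop:wall}(1), and Lemma \ref{lem:reg}(2) applies.

For the limit choose $\xi_0=x$ and replace $t$ by $t/\sqrt L$. For $L\ge1$ the integrand is then dominated by $C\exp(-\hbar\eta't^2/\sqrt{1+t^2})$, and $X$ tends to $1$ uniformly in $\xi$. Dominated convergence leaves $B(\kappa x,\kappa)h_n(x)$ times a Gaussian integral equal to $1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:imag}}
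The function $k_n$ satisfies
\begin{align}\label{eq:weak}
2\kappa L^2\langle\partial_Lk_n,v\rangle=\qf_L(k_n,v)\qquad\text{for all $v\in H^1_0(A)$.}
\end{align}
As $\kappa$ is imaginary, $\langle k_n,k_m\rangle$ is independent of $L$. Taking $v=\partial_Lk_n$ and using \eqref{eq:mono} shows that $\qf_L(k_n,k_n)$ is nonincreasing. Hence $k_n$ stays bounded in $H^1_0(A)$ as $L\to\infty$, and by Rellich's theorem the limit in Lemma \ref{lem:kn} holds in $L^2(A)$. Since $|B|=1$, we obtain
\begin{align}\label{eq:iso}
\langle k_n,k_m\rangle=\langle h_n,h_m\rangle\qquad\text{for all $L>0$.}
\end{align}

Next we show that the $k_n(L_1)$ are complete for every $L_1>0$. Let $\Pi_N$ be the orthogonal projection onto the span of the $h_m$ with $|m|\le N$. These projections tend strongly to the identity on $H^1_0(A)$. Given $f\in H^1_0(A)$, let $f_N(L)$ in the range of $\Pi_N$ solve \eqref{eq:weak} for all $v$ in this range, with $f_N(L_1)=\Pi_Nf$. As above, $\|f_N\|$ is constant and $\qf_L(f_N,f_N)$ is nonincreasing. So all $f_N(L)$ with $L\ge L_1$ lie in one compact subset $\mathcal K$ of $L^2(A)$. Moreover,
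\begin{align}\label{eq:Galerkin}
2\kappa L^2\frac d{dL}\langle f_N,k_n\rangle=\qf_L(f_N,\Pi_Nk_n-k_n)\longrightarrow0
\end{align}
as $N\to\infty$, uniformly on compact subintervals of $[L_1,\infty)$.

The limits $Bh_n$ form an orthogonal basis. Hence, given $\epsilon>0$, there are a finite set $I\subset P^{++}$ and a number $L>L_1$ such that
\[
\sum_{n\in I}\frac{|\langle v,k_n(L)\rangle|^2}{\|h_n\|^2}\ge\|v\|^2-\epsilon\qquad\text{for all $v\in\mathcal K$.}
\]
Take $v=f_N(L)$ and let $N\to\infty$. By \eqref{eq:Galerkin} the same inequality holds with $f$ and $k_n(L_1)$ in place of $v$ and $k_n(L)$. Together with \eqref{eq:iso} this proves completeness.

Finally let $f\in C_c^\infty(A)$. On the support of $f$, all $x$-derivatives of $X$ are bounded uniformly in $\xi$. Integration by parts against $e^{\kappa L(\xi,x)}$ shows that $\int_A\bar f\,\Xi_\xi\,dx$ decreases faster than any power of $|\xi|$. This holds uniformly on the contours obtained from $\cC(0)$ by decreasing $\eta'$ to $0$. Hence the series for $\cF_Lf$ converges, and in $\langle k_n,f\rangle$ we may move the contour to $V$. Folding $V$ onto $A$ gives $\langle k_n,f\rangle=\langle h_n,\cF_Lf\rangle$. Thus $\cF_L$ is the restriction of the unitary operator which maps $k_n(L)$ to $h_n$ for all $n$.\hfill$\square$

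\section{The Plancherel theorem at the critical level}\label{sec:crit}
We now turn to the operator $H_L$ itself. The integrals \eqref{eq:kn} will be replaced by their formal stationary phase expansions at $\kappa=0$. The leading term provides the eigenfunctions, and the next term determines their norms.

\subsection{The Bethe equations}
For $n\in P^{++}$ consider the equation
\begin{align}\label{eq:Bethe}
\nabla Y(p)=2\pi n,\qquad p\in V.
\end{align}
Let $Y''$ denote the Hessian of $Y$. By \eqref{eq:sigma-est}, Proposition \ref{prop:est-crit}, and Cauchy's estimate, there are $\zeta_1,C_2>0$ such that
\begin{align}\label{eq:Yest}
|\nabla Y(p)-Lp|\le C_2,\qquad\|Y''(p)-L\|\le\frac{C_2(1+\mu)^4}{1+\varrho(p)}\qquad\text{if $\zeta(p,L)<\zeta_1$.}
\end{align}
We call $n$ \emph{admissible at $L_1$} if for all $L\ge L_1$ one has $\zeta(p,L)<\zeta_1$ and $\|Y''(p)-L\|\le L/2$ on the ball $|Lp-2\pi n|\le C_2$. In this case $p\mapsto p-(\nabla Y(p)-2\pi n)/L$ is a contraction of this ball. So \eqref{eq:Bethe} has a unique solution $p_n$ in the ball, and $p_n$ is analytic in $L$. We set
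\begin{align}\label{eq:psin}
\psi_n=\sum_{w\in W}\sgn(w)\,\Xi_0(wp_n),\qquad E_n=2(\partial_LY)(p_n)=p_n^2+\cE(ip_n,0).
\end{align}

\begin{thm}\label{thm:crit}
Assume \eqref{eq:couplings}, and let $Y$ and $\Xi_0$ be given by \eqref{eq:Y} and \eqref{eq:Xi0}.
\begin{enumerate}
\item If $n,m$ are admissible at $L$, then $\psi_n$ is an eigenfunction of the self-adjoint operator $H_L$ with eigenvalue $E_n$, and
\begin{align}\label{eq:Gaudin}
\int_A\psi_n\overline{\psi_m}\,dx=\delta_{n,m}\,|W|\vol(A)\,\det Y''(p_n).
\end{align}
\item There is $L_0$ with the following property. For $L\ge L_0$ the function $Y$ is defined and strictly convex on all of $V$, every $n\in P^{++}$ is admissible, and $\{\psi_n\,|\,n\in P^{++}\}$ is an orthogonal basis of $L^2(A)$.
\item For each $L>0$ there is $\varrho_L$ such that every $n$ with $\varrho(n)\ge\varrho_L$ is admissible at $L$. The corresponding $E_n$ account for all but $O(\lambda^{(r-1)/2})$ of the eigenvalues of $H_L$ below $\lambda$, whose total number has order $\lambda^{r/2}$.
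\item Each function $E_n(L)$ extends real analytically from $(L_0,\infty)$ to $(0,\infty)$. For every $L>0$ the numbers $E_n(L)$, $n\in P^{++}$, form the spectrum of $H_L$, counted with multiplicities.
\end{enumerate}
\end{thm}

In Example \ref{eg:Ino} one has $P=\frac12\Z^r$ and $|W|\vol(A)=2^r$. This gives \eqref{eq:Bethe-intro} and \eqref{eq:Gaudin-intro} with $N=2n$. The proof of the theorem occupies the next three subsections.

\subsection{Stationary phase}
Let $S(p)$ be a real analytic function with a critical point $p_*$ at which the Hessian is positive definite. Let $G=\sum_k\kappa^kG_k(p)$ be a formal series of analytic functions near $p_*$. Put $\kappa=i\hbar$, truncate $G$ at an arbitrarily high order, and insert a cut-off function equal to $1$ near $p_*$. By \cite[Theorems 7.7.5, 7.7.6]{Hor90} the integral $(-2\pi\kappa)^{-r/2}\int e^{S/\kappa}G\,dp$ has an asymptotic expansion as $\hbar\downarrow0$. We denote it by
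\[
\cI_{p_*}\big[e^{S/\kappa}G\big]=e^{S(p_*)/\kappa}\,\big(\det S''(p_*)\big)^{-1/2}\big(G_0(p_*)+O(\kappa)\big).
\]
Each coefficient is a finite linear combination of derivatives of the $G_k$ at $p_*$. The expansion is independent of the cut-off and commutes with differentiation with respect to parameters. It is also unchanged by a substitution $p\mapsto wp+\hbar t$ with $w\in W$ and $t\in V$, because the integrals are.

\begin{prop}\label{prop:transport}
Let $n$ be admissible at $L_1$ and set $f_n=(\det Y''(p_n))^{-1/2}\psi_n$. For $L\ge L_1$ the function $f_n$ is regular and continuously differentiable in $L$ with values in $H^1_0(A)$. There is a regular function $f_n^{(1)}$ such that
\begin{align}\label{eq:transport}
H_Lf_n=E_nf_n,\qquad(H_L-E_n)f_n^{(1)}=2\,\partial_Lf_n.
\end{align}
\end{prop}
\begin{proof}
Write $a=ip$. As $Y$ is $W$-invariant, the function $Y(p)-2\pi(wn,p)$ has the critical point $wp_n$. Its critical value $Y_n=Y(p_n)-2\pi(n,p_n)$ and its Hessian determinant do not depend on $w\in W$. By \eqref{eq:WKB} we may therefore write
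\begin{align}\label{eq:formal-packet}
\sum_{w\in W}\sgn(w)\,\cI_{wp_n}\big[e^{2\pi i(wn,a)/\kappa}\,\Xi(a,\kappa)\big]=e^{Y_n/\kappa}\big(f_n+\kappa f_n^{(1)}+\cdots\big).
\end{align}
The coefficients on the right lie in $\cM$ and are continuously differentiable in $L$.

Let $\bar s_j\in W$ be the linear part of $s_j$. As $(wn,\theta^\vee)\in\Z$, the substitution $a\mapsto s_j\cdot a$ turns $e^{2\pi i(wn,a)/\kappa}$ into $e^{2\pi i(\bar s_jwn,a)/\kappa}$. Hence the left hand side of \eqref{eq:formal-packet} equals
\[
\frac12\sum_{w\in W}\sgn(w)\,\cI_{wp_n}\Big[e^{2\pi i(wn,a)/\kappa}\big(\Xi(a,\kappa)-\Xi(s_j\cdot a,\kappa)\big)\Big].
\]
By Proposition \ref{prop:wall}(2) and Lemma \ref{lem:reg}(1), the coefficients of \eqref{eq:diff} and all their derivatives in $p$ are $j$-regular. As $j$ is arbitrary, $f_n$ and $f_n^{(1)}$ are regular, and Lemma \ref{lem:reg}(2) applies.

The series \eqref{eq:formal-packet} satisfies \eqref{eq:heat-intro} because $\Xi$ does. Moreover, $2\,dY_n/dL=E_n$ by \eqref{eq:Bethe}. Comparing the coefficients of $\kappa^0$ and $\kappa^1$ gives \eqref{eq:transport}.
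\end{proof}

\subsection{The norm formula}
We prove part (1) of Theorem \ref{thm:crit}. The functions $f_n$ and $f_n^{(1)}$ lie in $H^1_0(A)$, and by \eqref{eq:transport} the differential operator $H_L$ maps them to $L^2(A)$. Hence they belong to the domain of the self-adjoint operator $H_L$.

We claim that $\langle f_n,f_m\rangle$ is independent of $L$. If the analytic functions $E_n(L)$ and $E_m(L)$ are different, then $\langle f_n,f_m\rangle$ vanishes for a dense set of $L$, and hence for all $L$. If they coincide, then \eqref{eq:transport} gives
\[
2\frac d{dL}\langle f_n,f_m\rangle=\big\langle(H_L-E_n)f_n^{(1)},f_m\big\rangle+\big\langle f_n,(H_L-E_n)f_m^{(1)}\big\rangle=0.
\]

It remains to let $L\to\infty$. By \eqref{eq:Yest} one has $p_n\to0$ and $L^{-r}\det Y''(p_n)\to1$. As $\vartheta_\alpha(0)=0$ and $\nabla F\to0$, Equation \eqref{eq:Bethe} then gives $Lp_n\to2\pi n$. Proposition \ref{prop:est-crit} and \eqref{eq:gain} show that $\partial_\kappa F(iwp_n,0)\to0$ and that $\varphi(iwp_n,0)\to1$ locally uniformly on $A$. Therefore $f_n\to h_n$ locally uniformly on $A$.

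No mass is lost at the boundary. Indeed, $L^2E_n$ is bounded, so $\|\nabla f_n\|^2\le\qf_L(f_n,f_n)\le C\|f_n\|^2$. Hardy's inequality yields
\[
\int_{\ell(x)<t}|f_n|^2\,dx\le Ct^2\|f_n\|^2
\]
with $C$ independent of $t$ and $L$. Taking $t$ small shows first that $\|f_n\|$ is bounded, and then that $f_n\to h_n$ in $L^2(A)$. Thus $\langle f_n,f_m\rangle=\langle h_n,h_m\rangle$, which is \eqref{eq:Gaudin}.

\subsection{Completeness}
For parts (2) and (4) we use the following theorem of Rellich and Kato \cite[Theorem VII.3.9, Remark VII.4.22]{Kat76}. Consider closed sectorial forms with a common domain which depend holomorphically on a parameter near a real interval. Assume that on the interval they are symmetric and define operators with compact resolvent. Then there are real analytic functions $\lambda_k$ on the interval which, at each point, list all eigenvalues with multiplicities.

To prove (2), replace the couplings by $1+t(g-1)$ and $1+t(g'-1)$ for $0\le t\le1$. They satisfy \eqref{eq:couplings}. The bound $\|U\|_{x_0,L}\le\mu$ holds with the original $\mu$, even for complex $t$ near $[0,1]$. Hence the constants in \eqref{eq:Yest} can be chosen independently of $t$, and $Y$ is analytic in $t$. As $\mu\to0$ for $L\to\infty$, there is $L_0$ such that $\zeta(p,L)<\zeta_1$ and $\|Y''(p)-L\|\le L/2$ for all $p\in V$, $t\in[0,1]$, and $L\ge L_0$. So $Y$ is strictly convex and every $n$ is admissible.

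Fix $L\ge L_0$. By the implicit function theorem each $E_n(t)$ is analytic on $[0,1]$. By Hardy's inequality the Rellich-Kato theorem applies to $\qf_L$ with the parameter $t$, and it gives eigenvalue branches $\lambda_k(t)$ of $H_L$. Choose $t_*$ at which no two different functions among the countably many $E_n$ and $\lambda_k$ take the same value. Part (1) at $t_*$ shows that
\[
\#\{n\,|\,E_n\equiv e\}\le\#\{k\,|\,\lambda_k\equiv e\}
\]
for every analytic function $e$. At $t=0$ one has $U=0$, and the numbers $E_n=4\pi^2n^2/L^2$ form the whole spectrum. Summing over all $e$ with a given value $e(0)$ therefore gives the same finite number on both sides. Hence all these inequalities are equalities. At $t=1$ it follows that each eigenspace of $H_L$ is spanned by functions $\psi_n$. This proves (2).

The Rellich-Kato theorem also applies to $\qf_L$ with the parameter $L\in(0,\infty)$. By (2), at a generic point of $(L_0,\infty)$ the resulting branches can be matched bijectively with the functions $E_n(L)$. Matched functions agree on $(L_0,\infty)$. This proves (4).

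Finally let $L>0$ be arbitrary. For $L'\ge L_0$ the conditions in the definition of admissibility hold for all $n$. For $L'$ in the compact interval $[L,L_0]$ they hold by \eqref{eq:Yest} as soon as $\varrho(n)$ is large. This gives $\varrho_L$. For these $n$ one has $E_n\le(2\pi|n|/L+C)^2$. On the other hand $U\ge0$, so $H_L$ has at most as many eigenvalues below $\lambda$ as there are $n\in P^{++}$ with $2\pi|n|/L<\sqrt\lambda$. The two counts differ only by lattice points within a bounded distance of the walls or of the bounding sphere. There are $O(\lambda^{(r-1)/2})$ of them. This proves (3) and completes the proof of Theorem \ref{thm:crit}.\hfill$\square$

\begin{eg}
In the Heun case, Equation \eqref{eq:phi} gives
\[
F(ip,0)=-\frac{\big(l_0(l_0+1)-l_1(l_1+1)\big)\big(l_3(l_3+1)-l_2(l_2+1)\big)}{1+4p^2}\,q+O(q^2).
\]
The Bethe equation is $Lp-\frac12\vartheta_{\alpha_0}(2p)-\frac12\vartheta_{\alpha_1}(2p)+\frac d{dp}F(ip,0)=\pi N$ with $N\in\N$. By Theorem \ref{thm:crit}(3) it gives all but finitely many eigenvalues for every $L>0$.
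\end{eg}

\begin{rema}\label{rem:NS}
For $R$ of type $A_r$, Negu\c{t} proved that the normalized formal solution of \eqref{eq:heat-intro} is the instanton partition function with adjoint matter and a full surface defect, multiplied by a power of the affine Weyl denominator \cite{Neg11}. Hence $F(a,0)$ is the Nekrasov-Shatashvili limit of this partition function, up to a summand independent of $a$. In this sense \eqref{eq:Bethe} is the quantization condition called type A in \cite{NS09}. Our proofs do not use this interpretation.
\end{rema}

\appendix
\section{Jacobi functions}\label{app}
We recall standard facts, see \cite{Koo84}. Let $g\ge g'\ge1$ and let $u$ be given by \eqref{eq:u}. The function
\[
J_\nu(s)=\frac{\sinh^g(s/2)\cosh^{g'}(s/2)}{\Gamma(g+\frac12)}\;{}_2F_1\Big(\frac{g+g'+\nu}2,\frac{g+g'-\nu}2;g+\frac12;-\sinh^2\frac s2\Big)
\]
solves $f''-uf=\frac14\nu^2f$. It is entire in $\nu$, and $s^{-g}J_\nu(s)$ is even and holomorphic for $|\im s|<\pi$. For $\nu\notin\Z$ the connection formula of the hypergeometric function gives $J_\nu=J_\nu^++J^+_{-\nu}$. Here $J^+_\nu$ is the solution of the form $c(\nu)e^{\nu s/2}(1+\sum_{k\ge1}c_ke^{-ks})$, which converges for $\re s>0$, and
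\[
c(\nu)=\frac{2^{-\nu}\,\Gamma(\nu)}{\Gamma\big(\frac{\nu+g+g'}2\big)\Gamma\big(\frac{\nu+g-g'+1}2\big)}.
\]

Gauss' contiguous relations express $\cosh(s)J_\nu$ as a linear combination of $J_\nu$ and $J_{\nu\pm2}$, with coefficients rational in $\nu$. This is the three term recurrence of the Jacobi polynomials for arbitrary degree. The substitution $s\mapsto2s$ turns the equation with parameters $(g,1,\nu)$ into the one with parameters $(g,g,2\nu)$. So for $g'=1$, the product $\cosh(s/2)J_\nu$ is a linear combination of $J_\nu$ and $J_{\nu\pm1}$ of the same kind. Let $\pi(s)$ be a polynomial in $\cosh s$, or in $\cosh(s/2)$ if $g'=1$. Iterating these relations, and separating the exponents in $\frac12(\nu+\Z)$ from those in $\frac12(-\nu+\Z)$, one obtains finite sums
\begin{align}\label{eq:recurrence}
\pi(s)J^+_{\pm\nu}(s)=\sum_k\pi_k(\nu)J^+_{\pm(\nu+k)}(s)
\end{align}
with the same rational coefficients $\pi_k$ for both signs.

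The function $b(\nu)=\nu c(\nu)$ is holomorphic without zeros for $\re\nu>-1$. For $|\re\nu|<1$ set
\[
\sigma(\nu)=\log b(\nu)-\log b(-\nu),\qquad\vartheta(t)=i\sigma(it),\qquad\Theta(t)=\int_0^t\vartheta(t')\,dt'.
\]
The phase shift $\vartheta$ is odd and real on $\R$. Stirling's formula gives $b'(\nu)/b(\nu)=(1-g)/\nu+O(\nu^{-2})$ as $\im\nu\to\pm\infty$. Hence
\begin{align}\label{eq:sigma-est}
|\sigma'(\nu)|\le\frac C{1+|\nu|^2}\qquad\text{for $|\re\nu|\le\tfrac12$,}
\end{align}
uniformly for $(g,g')$ in a compact set. In particular $\vartheta$ is bounded on $\R$.

\end{document}
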